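\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbf I}
\newcommand{\cV}{\mathcal V}
\newcommand{\ind}{\mathds 1}
\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}
\title{Failure of mean-field behaviour below dimension six in continuum and lattice percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the Boolean model on $\R^d$ with arbitrary bounded grains, together with a lattice version that contains bond and site percolation on $\Z^d$. The mean cluster size $\chi(t)$ is at least $c/(t_c-t)$, and in high dimensions this mean-field bound is sharp. We show that it is never sharp for $2\le d\le5$: the product $(t_c-t)\chi(t)$ is unbounded, and so is $\sqrt n$ times the probability that a critical cluster has at least $n$ points. In particular the triangle condition fails on $\Z^4$ and $\Z^5$. Nothing is assumed about other critical exponents.\\
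The main step, valid in every dimension, is that a mean-field bound on $\chi$ forces the correlation length to grow at most like $(t_c-t)^{-1/2-o(1)}$. To prove it we count cutsets of size two, and then compare near-critical connections with a reversible random walk on subcritical clusters.
\end{abstract}

\section{Introduction}
Fix $d\ge2$ and let $G$ be either $\R^d$ with Lebesgue measure or $\Z^d$ with counting measure. Let $\Q$ be a probability measure on the nonempty compact subsets of a ball $B_R\subset\R^d$. We require no symmetry and no lower bound on the size of these grains. Let $X$ be the space of pairs $x=(\bar x,Z)$ of a position $\bar x\in G$ and a grain $Z\subset B_R$, with the product measure $dx$, and let $\eta_t$ be a Poisson process on $X$ with intensity $t\,dx$. Two points $(\bar x,Z)$ and $(\bar y,Z')$ are \emph{adjacent} if $\bar x+Z$ meets $\bar y+Z'$. Multiple points count as different vertices.

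For $G=\R^d$ this is the Boolean model of \cite{Zie16}. For $G=\Z^d$ we get bond percolation with $p=1-e^{-t/d}$ if $\Q$ is uniform on the sets $\{0,e_i\}$. We get site percolation with $p=1-e^{-t}$ if the grain is $\{0,\pm e_1/2,\dots,\pm e_d/2\}$.

Let $K(x)$ be the cluster of $x$ in $\eta_t+\delta_x$. Put $o:=(0,Z_0)$, and let $\tau_t(z)$ be the probability that $o$ and $(z,Z_1)$ are connected when both are added to $\eta_t$. Here $Z_0,Z_1\sim\Q$ are independent of each other and of $\eta_t$. The \emph{susceptibility} and the \emph{correlation length} are given by
\begin{align}
\chi(t):=\E_t|K(o)|=1+t\int_G\tau_t,\qquad \xi(t)^2:=\frac{\int_G(1+|z|^2)\tau_t(z)\,dz}{\int_G\tau_t}.
\end{align}
We assume that the critical intensity $t_c:=\sup\{t\mid\P_t[|K(o)|=\infty]=0\}$ is finite.

The phase transition is sharp: $\chi$ is finite below $t_c$ and infinite at $t_c$ (see \cite{AB87} for lattices and \cite{Zie16} for the Boolean model). The proofs come with mean-field lower bounds, and the next question is when these give the true behaviour. They do in high dimensions \cite{HS90,FH17,HHLM19}, and they are predicted to do so exactly for $d>6$. The recent proofs that there is no infinite cluster at criticality (see \cite{KN24,Gou26}) do not address this question.

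Section 2 collects the tools. In Section 3 we state our result, that $\chi(t)\le C/(t_c-t)$ is possible only for $d\ge6$, compare it with earlier work and reduce it to two propositions. Section 4 shows that this bound on $\chi$ forces large clusters to be spread out and, at almost all scales, to touch each other rarely. Section 5 shows that clusters which touch rarely spread at most diffusively.

\section{Preliminaries}
We use three standard facts about Poisson processes. The first is the Mecke equation \cite{LP17},
\begin{align}
\E\sum_{x_1,\dots,x_k\in\eta_t}^{\neq}f(x_1,\dots,x_k,\eta_t)=t^k\int\E f\Big(x_1,\dots,x_k,\eta_t+\sum_i\delta_{x_i}\Big)\,dx_1\cdots dx_k .
\end{align}
The second is the Harris--FKG inequality \cite{LP17}. The third is the BK inequality \cite{vdB96,HHLM19}: the probability that several increasing events are witnessed by disjoint finite sets of Poisson points is at most the product of their probabilities. Points added by hand may be shared by the witnesses.

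Write $N(K)\subset X$ for the set of points adjacent to a finite set $K$. Its measure is at most a constant times $|K|$. Given that $K$ is a cluster, the remaining points form a Poisson process on $X\setminus N(K)$.

We parametrize the subcritical phase by
\[
t(s):=t_c(1-1/s),\qquad s\ge2 .
\]
To dispose of the grains, let $\rho$ be the indicator function of $B_{2R}\cap G$ and put
\begin{align}\label{eq:u}
u_s:=\rho+t_c\,\rho*\rho+t_c^2\,\rho*\tau_{t(s)}*\rho .
\end{align}
This function is even, increasing in $s$ and bounded uniformly in $s$. Applying the Mecke equation to the first and last Poisson point of a path shows that any $x,y\in X$ are connected at intensity $t(s)$ with probability at most $u_s(\bar y-\bar x)$. Thinning then gives, for all $t\le t_c$,
\begin{align}\label{eq:short}
\P_t[x\leftrightarrow y\text{ by a path with at most $s$ edges}]\le(1-1/s)^{-s}u_s(\bar y-\bar x)\le4u_s(\bar y-\bar x).
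\end{align}
For $t'>t=t(s)$, cutting a path at the points of $\eta_{t'}\setminus\eta_t$ gives $\tau_{t'}\le\sum_{k\ge1}(t'-t)^{k-1}u_s^{*k}$. Since $\chi(t')=\infty$ for $t'>t_c$, we obtain the mean-field bound $\|u_s\|_1\ge s/t_c$. We are concerned with its converse,
\begin{align}\label{eq:MF}
\sup_{t<t_c}\,(t_c-t)\chi(t)<\infty. \tag{MF}
\end{align}
Constants $c,C$ may depend on the model and on this supremum, but on nothing else unless indicated. Under \eqref{eq:MF},
\begin{align}\label{eq:M}
\|u_s\|_1\asymp\int\tau_{t(s)}\asymp s,\qquad M(s):=\int(1+|z|^2)u_s(z)\,dz\asymp s\,\xi(t(s))^2 .
\end{align}
Marking two points on a path and using BK shows that $M(s)\le Cs^3$, so $M(s)$ is finite.

The next two lemmas adapt known arguments to our setting. For the first see \cite{New86,Hut22,DM21} in one direction and \cite{Hut20,Van} in the other. The second is a form of Hutchcroft's hyperscaling inequality \cite{Hut21}.

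\begin{Lem}\label{lem:tail}
Condition \eqref{eq:MF} holds if and only if $\sup_n\sqrt n\,\P_{t_c}[|K(o)|\ge n]<\infty$. In that case, for all $x\in X$, $t\le t_c$ and $n\ge1$,
\begin{align}\label{eq:tail}
\P_t[|K(x)|\ge n]\le Cn^{-1/2},\qquad\E_t\min(|K(x)|,n)\le Cn^{1/2}.
\end{align}
\end{Lem}
\begin{proof}
Explore $K(x)$ by repeatedly taking a point found so far and revealing the unrevealed part of its neighbourhood. After at most $n$ steps we know whether $|K(x)|\ge n$.

Assume \eqref{eq:MF} and put $t=t(s)$. At intensity $t$ the revealed region has mean measure at most $Cs$. By the chain rule, the relative entropy of the exploration at $t$ with respect to that at $t_c$ is at most $Cs\,(t\log(t/t_c)-t+t_c)\le C/s$. Relative entropy dominates the squared Hellinger distance, so
\[
\P_{t_c}[|K(x)|\ge n]\le2\P_t[|K(x)|\ge n]+C/s\le Cs/n+C/s .
\]
Taking $s=2\sqrt n$ proves \eqref{eq:tail}.

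Conversely, assume the tail bound for $K(o)$. The Mecke equation for the neighbours of $x$ gives $\sup_x\E_{t_c}[1-e^{-h|K(x)|}]\le m:=C\sqrt h$. Take $h$ so small that $m\le1/2$, and tilt the law of the full exploration of $K(x)$ at $t_c$ by $e^{-h|K(x)|}$. Given the past, the configuration $\omega$ revealed in the next step has a density proportional to $\Phi(\omega):=\E[e^{-h|K(x)|}\mid\text{past},\omega]$ with respect to the Poisson law.

Adding a point $z$ to $\omega$ enlarges the final cluster at most by the cluster of $z$ in the unrevealed points. Harris--FKG therefore gives $\Phi(\omega+\delta_z)\ge(1-m)\Phi(\omega)$. So $\omega$ has an increasing density with respect to a Poisson process of intensity $(1-m)t_c$, and dominates that process. Coupling step by step, the tilted cluster dominates the cluster at intensity $(1-m)t_c$. Since $ve^{-v}\le1-e^{-v}$,
\[
\chi((1-m)t_c)\le2\sup_x\E_{t_c}\big[|K(x)|e^{-h|K(x)|}\big]\le 2m/h=C/m ,
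\]
which is \eqref{eq:MF}.
\end{proof}

\begin{Lem}\label{lem:level}
Under \eqref{eq:MF} we have $|\{u_s>\lambda\}|\le s^{1/4}+C\lambda^{-3/2}$ for all $\lambda>0$ and $s\ge2$.
\end{Lem}
\begin{proof}
It suffices to show that $\int_Eu_s\le Cv^{1/3}$ for all $E\subset G$, where $v:=\max(|E|,s^{1/4})$. By \eqref{eq:u} we may replace $u_s$ by $\tau_{t(s)}$. We thus have to bound the mean of the number $Y$ of Poisson points of $K(o)$ with position in $E$, at intensity $t(s)$.

Mark each Poisson point with position in $E$ independently with probability $1/n$. By \eqref{eq:tail}, a given point is connected to another, marked point with probability at most $Cn^{-1/2}$. If $Y\ge30n$, then with probability at least $1/2$ the cluster contains $15$ marked points. Root a spanning tree at $o$, and let $y$ be a deepest vertex whose subtree contains two marked points. There are two cases.
\begin{itemize}
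\item Some marked point lies outside this subtree. Then a path from $o$ to a marked point and a path between two marked points occur disjointly.
\item All marked points lie in this subtree. Then $14$ disjoint paths lead from $y$ to marked points, and they are disjoint from a path from $o$ to $y$.
\end{itemize}
By Mecke and BK, $\P[Y\ge30n]\le Cn^{-1/2}(v/n)n^{-1/2}+Csn^{-7}$. We use this for $n\ge v^{2/3}$ and \eqref{eq:tail} otherwise, and obtain $\E Y\le Cv^{1/3}+Csv^{-4}\le Cv^{1/3}$.
\end{proof}

\section{No mean-field behaviour below dimension six}
\begin{Thm}\label{thm:main}
Suppose that \eqref{eq:MF} holds. Then
\begin{enumerate}
\item $\xi(t)\le(t_c-t)^{-1/2-o(1)}$ as $t\uparrow t_c$,
\item $\displaystyle\sum_{k\ge1}8^k\,\xi(t(2^k))^{-d}<\infty$,
\item $d\ge6$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor:main}
For $2\le d\le5$ and every bounded grain distribution with $t_c<\infty$,
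\begin{align}
\limsup_{t\uparrow t_c}\,(t_c-t)\chi(t)=\infty,\qquad\limsup_{n\to\infty}\sqrt n\,\P_{t_c}[|K(o)|\ge n]=\infty .
\end{align}
For bond percolation on $\Z^d$ in these dimensions the triangle diagram diverges:
\[
\sum_{x,y\in\Z^d}\P_{p_c}[0\leftrightarrow x]\,\P_{p_c}[x\leftrightarrow y]\,\P_{p_c}[y\leftrightarrow0]=\infty .
\]
For $d=6$ the bounds $\chi(t)\le C(t_c-t)^{-1}$ and $\xi(t)\le C(t_c-t)^{-1/2}$ cannot both hold.
\end{Cor}

The closest earlier results are due to Chayes and Chayes \cite{CC87} and Tasaki \cite{Tas87}. Their hyperscaling inequalities show that for $d<6$ the critical exponents cannot \emph{all} take their mean-field values. Under \eqref{eq:MF} they say, roughly, that $\xi(t)\ge c(t_c-t)^{-3/d}$. To conclude $d\ge6$ one must also assume that a spatial exponent is mean-field, for instance that $\xi(t)\approx(t_c-t)^{-1/2}$.

The known proofs of this last relation use the lace expansion or start from the decay of the critical two-point function; see \cite{PS26} for a recent one. Without such input one only has $\xi\le C\chi$. This excludes \eqref{eq:MF} in the plane, where stronger lattice results are known \cite{KZ87}. It is borderline for $d=3$ and gives nothing for $d=4,5$. As far as we know, Corollary \ref{cor:main} is new in these two dimensions, also on the lattice. Item 1 of the theorem supplies the missing spatial information. Some restriction on the range is necessary, because long-range models can be mean-field in low dimensions \cite{HHS08}.

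The result has limits. It gives no rate, so it does not prove the predicted strict inequalities $\gamma>1$ and $\delta>2$ between exponents. It says nothing about the percolation probability above $t_c$. For $d=6$ it does not exclude \eqref{eq:MF} by itself.

We describe the proof informally first. At intensity $t(s)$ a large cluster has about $s^2$ points, and a long connection has about $s$ pivotal points. Two large clusters interact appreciably if the set where they touch has measure of order $s$, because raising the intensity by $1/s$ then joins them twice. The strength of this interaction is controlled by
\begin{align}
g(s):=u_s^{*4}(0)/s .
\end{align}
If $g(s)$ is not small, a positive share of all connections is crowded into a volume of order $s^3$. The two sides of a pivotal point then touch each other many times, and adding a point where they touch creates a cutset of size two. A deterministic bound on the number of such cutsets shows that this happens at few scales.

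If $g(s)$ is small, a connection at a somewhat higher intensity is a walk on the clusters at intensity $t(s)$. The transition weights of this walk are symmetric, so it moves at most diffusively. This requires no information on the microscopic geometry of the clusters. The two steps are the following propositions.

\begin{Prop}\label{prop:A}
Under \eqref{eq:MF}, item 2 of Theorem \ref{thm:main} holds, and for every $\gamma>0$ the set $\{k\in\mathbb N\mid g(2^k)>\gamma\}$ has density zero.
\end{Prop}

\begin{Prop}\label{prop:B}
Under \eqref{eq:MF} there is a constant $C_0$ such that $M(Ls)\le C_0L^8M(s)$ for all $L,s\ge2$. Moreover, for every $L\ge2$ there is $\gamma_L>0$ such that
\begin{align}
M(Ls)\le C_0L^2M(s)\qquad\text{whenever }g(s)\le\gamma_L\text{ and }s\ge1/\gamma_L .
\end{align}
\end{Prop}

\noindent\emph{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}.}
Let $L$ be a power of two. By Proposition \ref{prop:A}, the second bound of Proposition \ref{prop:B} applies to all but $o(n)$ of the scales $s=L,L^2,\dots,L^n$. Hence $M(L^n)\le(C_0L^2)^nL^{o(n)}$. As $M$ is increasing and $L$ is arbitrary, $M(s)\le s^{2+o(1)}$. By \eqref{eq:M} this is item 1. Item 2 is part of Proposition \ref{prop:A}. Together they give $3\le d/2$.

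The first statement of the corollary is item 3, and the second follows from Lemma \ref{lem:tail}. Aizenman and Newman \cite{AN84} proved that for bond percolation on $\Z^d$ a finite triangle diagram implies that the mean cluster size is at most $C/(p_c-p)$. That mean is comparable to our $\chi$, so the diagram is infinite. The statement for $d=6$ follows from item 2. \qed

\section{Lower bounds for the spread of large clusters}
This section proves Proposition \ref{prop:A}. We assume \eqref{eq:MF} throughout.

We begin with a deterministic fact. Let $\Gamma$ be a finite graph in which two vertices $o,x$ are connected. A vertex other than $o,x$ is \emph{pivotal} if its removal disconnects them. All self-avoiding paths from $o$ to $x$ visit the pivotal vertices in the same order. Two non-pivotal vertices $y,f\notin\{o,x\}$ are \emph{partners} if removing both disconnects $o$ from $x$.

The partners of $y$ are pivotal in $\Gamma-y$, so they are ordered. Let $r(y,f)$ be the number of partners of $y$ that are equal to $f$ or come after $f$. The \emph{rank} of the pair is $\max(r(y,f),r(f,y))$.

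\begin{Lem}\label{lem:cuts}
The sum of $1/\mathrm{rank}$ over all ordered pairs of partners is at most twice the number of vertices other than $o,x$ that lie on a self-avoiding path from $o$ to $x$.
\end{Lem}
\begin{proof}
Fix $y$ and list its partners $f_1,f_2,\dots$ starting from the end nearest to $x$, so that $r(y,f_k)=k$. We claim that $i_k:=r(f_k,y)$ is nonincreasing in $k$.

Let $f=f_k$ and $f'=f_l$ with $l<k$, and let $y'$ be a partner of $f$ that comes after $y$. Take any self-avoiding path from $o$ to $x$ and consider its last visit to $\{y,f\}$. If this visit is at $y$, the path afterwards meets $y'$. If it is at $f$, the path afterwards meets $f'$. Hence $y'$ and $f'$ are partners; they are distinct because neither is pivotal. A path that avoids $f'$ must meet $y$ and then $y'$, so $y'$ comes after $y$ also in $\Gamma-f'$. This proves $i_l\ge i_k$.

If $k^*$ is the largest $k$ with $k\le i_k$, then $\sum_{k:\,k\le i_k}1/i_k\le k^*/i_{k^*}\le1$. Every vertex with a partner lies on a self-avoiding path from $o$ to $x$. We sum over $y$ and use the symmetry between $y$ and $f$.
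\end{proof}

The next lemma says that the pieces of a long connection can be confined to a volume of order $s^3$ for only boundedly many dyadic scales $s$.

\begin{Lem}\label{lem:contact}
For every $a>0$ there are $b>0$ and $C_a<\infty$ with the following property. Let $T\ge1/b$ and $E\subset G$ satisfy $\int_E\tau_{t(T)}\ge aT$. Let $\mathcal S$ be a set of powers of two in $[1/b,bT]$, and for $s\in\mathcal S$ let $D_s\subset G$ satisfy
\begin{align}\label{eq:confined}
\int_Eu_T*(u_s\ind_{G\setminus D_s})*u_T\le b\,sT^2 .
\end{align}
Then $\sum_{s\in\mathcal S}s^3/|D_s|\le C_a$.
\end{Lem}
\begin{proof}
For a function $F$ of the graph $\Gamma$ on $\eta_t+\delta_o+\delta_x$ put $\langle F\rangle:=\int_X\E F\,dx$. When $o\leftrightarrow x$, let $y_1,\dots,y_J$ be the pivotal points in their order, and let $\ell$ be the graph distance from $o$ to $x$. Otherwise put $J=\ell=0$.

In the monotone coupling, $o$ and $x$ become connected at the arrival of a point which is then pivotal. The Mecke equation thus gives the Margulis--Russo formula
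\[
\int_E\tau_{t_2}-\int_E\tau_{t_1}=\int_{t_1}^{t_2}\langle J\ind\{\bar x\in E\}\rangle\,\frac{dt}t,\qquad t_1<t_2<t_c .
\]
By \eqref{eq:M} we have $\int\tau_{t(caT)}\le aT/2$ for a small $c$. So we can fix $t\in[t_c/2,t(T)]$ with
\[
\langle J\ind\{\bar x\in E\}\rangle\ge a'T^2,
\]
where $a'>0$ depends only on $a$. By Mecke and BK, the number of points on self-avoiding paths from $o$ to $x$ has $\langle\cdot\rangle$ at most $CT^2$. In particular $\langle\ell\rangle\le CT^2$.

\emph{Good triples.} Fix $s\in\mathcal S$ and put $m:=\lfloor\theta s\rfloor$ and $n:=\lceil\delta s^2\rceil$, where $\theta,\delta\in(0,1)$ are chosen below. For $\bar x\in E$ consider the triples
\[
(z',y,z)=(y_{i'},y_i,y_{i''}),\qquad m<i\le J-m,\quad i-m\le i'<i<i''\le i+m .
\]
Their number has $\langle\cdot\rangle$ at least $m^2(a'T^2-CmT)\ge m^2a'T^2/2$, if $b$ is small.

In $\Gamma-y$, the \emph{branch} of $z$ consists of $z$ and the points of its cluster that $z$ separates from $x$. The branch of $z'$ is defined in the same way with $o$ in place of $x$. Call a triple \emph{good} if $\bar z-\bar z'\in D_s$ and both branches have at least $n$ points. We discard three kinds of triples.
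\begin{itemize}
\item Those for which $y_{i-m}$ and $y_{i+m}$ have graph distance more than $s$. These distances add up to at most $2m\ell$, so the loss is at most $Cm^2\theta T^2$.
\item The remaining ones with $\bar z-\bar z'\notin D_s$. A geodesic splits at $z'$ and $z$ into three disjoint paths, and each pair $(z',z)$ belongs to at most $m$ triples. By \eqref{eq:short}, BK and \eqref{eq:confined}, the loss is at most $CmbsT^2$.
\item Those with a branch of fewer than $n$ points, say that of $z$. Apply the Mecke equation to $y$ and $z$, and use stationarity to fix $\bar x$ and integrate over $\bar o$. Reveal first the cluster $K_1$ of $x$ without $z$, then the cluster $K_2$ of $z$ off $K_1$, which is the branch, and finally the rest. We need $z\in N(K_1)$, $y\in N(K_2)$, and a connection from $y$ to $o$ off $K_1\cup K_2$. Integrating over $o$, $y$ and $z$ in turn gives the factors $CT$, $C\,\E\min(|K_2|,n)\le C\sqrt n$ and $CT$. So the loss is at most $Cm\sqrt n\,T^2$.
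\end{itemize}
Choose $\theta$, then $\delta$, then $b$ small, depending only on $a$. The number of good triples then has $\langle\cdot\rangle$ at least $c_as^2T^2$.

\emph{Many contacts.} For $z',z\in\eta_t$ let $Y(z',z)\subset X$ be the set of $y$ for which $(z',y,z)$ is a good triple after $y$ is added. By the Mecke equation,
\[
\Big\langle\sum_{z',z}|Y(z',z)|\Big\rangle\ge c_as^2T^2 .
\]
If $Y(z',z)$ is nonempty, then $\bar z-\bar z'\in D_s$, and the events $o\leftrightarrow z'$, $|K(z')|\ge n$, $|K(z)|\ge n$ and $z\leftrightarrow x$ occur disjointly. By \eqref{eq:tail}, the number of such pairs has $\langle\cdot\rangle$ at most $CT^2|D_s|/n$. The Cauchy--Schwarz inequality yields
\begin{align}\label{eq:CS}
\Big\langle\sum_{z',z}|Y(z',z)|^2\Big\rangle\ge c_as^6T^2/|D_s| .
\end{align}

Let $y,f\in Y(z',z)$ and add both to $\Gamma$. Each of them joins $o$ to $x$, which were not connected, so they are partners. In the enlarged graph $z$ is pivotal. So is every point that comes after $z$ and is pivotal when only one of $y,f$ is added. The rank of $(y,f)$ is therefore at most $m\le s$.

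Each $y$ lies in at most $m^2$ of the sets $Y(z',z)$. Hence \eqref{eq:CS} and the Mecke equation give
\[
\big\langle\#\{\text{ordered pairs of partners of rank at most }s\}\big\rangle\ge c_as^4T^2/|D_s| .
\]
Divide by $s$ and sum over $s\in\mathcal S$. A pair of rank $r$ contributes at most $2/r$ to the left side, so by Lemma \ref{lem:cuts} that side is at most $CT^2$.
\end{proof}

\noindent\emph{Proof of Proposition \ref{prop:A}.}
For item 2 take $E=G$, so that $a$ does not depend on $T$, and let $D_s$ be the ball of radius $C_1\xi(t(s))$ in $G$. By \eqref{eq:M} and Markov's inequality, \eqref{eq:confined} holds if $C_1$ is large. Now let $T\to\infty$.

For the second claim define, for $s=2^k$ and $B\in\mathbb N$,
\[
F_k(B):=\frac1s\int u_s\,\ind\{u_s\ge1/(Bs^2)\} .
\]
This quantity is increasing in $B$ and at most $C$. Young's inequality gives $g(s)^{1/3}\le s^{-1/3}\int u_s^{4/3}$. Split the integral at the levels $1/(Bs^2)$ and $B/s^2$, and treat the top part with Lemma \ref{lem:level} and the boundedness of $u_s$. This gives
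\[
g(s)^{1/3}\le CB^{-1/3}+B^{1/3}F_k(B)+CB^{-1/6}+Cs^{-1/12}.
\]
So it suffices to show that for fixed $B_0$ and $\gamma>0$ the set $\mathcal K:=\{k\mid F_k(B_0)\ge\gamma\}$ has density zero.

Suppose instead that $|\mathcal K\cap[1,n]|\ge\alpha n$ along a sequence of $n$, with $\alpha>0$. Passing to a subsequence, $n^{-1}\sum_{k\le n}F_k(B)$ converges for each $B$ to a limit $\bar F(B)$, which is increasing and bounded in $B$.

Let $k\in\mathcal K$ be large and put $T=2^k$. The set $\{u_T\ge1/(B_0T^2)\}$ has measure at most $CB_0T^3$. By \eqref{eq:u} it has a translate $E$ with $\int_E\tau_{t(T)}\ge aT$, where $a=c\gamma$. Let $b$ and $C_a$ be given by Lemma \ref{lem:contact}, and fix $i_0$ with $2^{-i_0}\le b$.

For $s=2^{k-i}$ put $D_s:=\{u_s\ge1/(Bs^2)\}$, so that $|D_s|\le CBs^3$. For $B'>B$ we split $u_s\ind_{G\setminus D_s}$ at the level $1/(B's^2)$. The left side of \eqref{eq:confined} is then at most
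\[
CsT^2\big(\Delta_{k-i}+B_08^i/B'\big),\qquad\Delta_j:=F_j(B')-F_j(B)\ge0 .
\]
Thus there is $b_1>0$, independent of $B$ and $B'$, such that \eqref{eq:confined} holds whenever $\Delta_{k-i}\le b_1$ and $B_08^i/B'\le b_1$.

We now choose the parameters in this order. First take $B$ with $\sup\bar F-\bar F(B)\le\alpha b_1/8$. Then take an integer $m$ with $m/2>CBC_a$, where $C$ is the constant in the bound on $|D_s|$. Finally take $B'>B$ with $B_08^{i_0+m}/B'\le b_1$.

For large $n$ in our sequence we have $\sum_{j\le n}\Delta_j\le n\alpha b_1/4$. By averaging over $\mathcal K\cap[1,n]$ we find arbitrarily large $k\in\mathcal K$ with
\[
\sum_{i=i_0+1}^{i_0+m}\Delta_{k-i}\le mb_1/2 .
\]
At least $m/2$ of the corresponding scales satisfy \eqref{eq:confined}. Each contributes at least $1/(CB)$ to the sum in Lemma \ref{lem:contact}, which is a contradiction. \qed

\section{Diffusive upper bounds for the correlation length}
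This section proves Proposition \ref{prop:B}, again under \eqref{eq:MF}. The graph formed by subcritical clusters and sprinkled connections was used for the hypercube in \cite{BBN24}, and the role of the associated operator is familiar from inhomogeneous random graphs \cite{BJR07}. The estimate \eqref{eq:dirichlet} below is a version of the classical fact that stationary reversible walks are at most diffusive (see \cite{Bal92}).

Fix $L,s\ge2$ and put $t=t(s)$, $t'=t(Ls)$ and $\varepsilon=t'-t\le t_c/s$. Write $\eta=\eta_t$ and $\eta'=\eta+\zeta$, where the \emph{sprinkled} points $\zeta$ form an independent Poisson process of intensity $\varepsilon$. A \emph{cluster} is a component of $\eta$ and a \emph{supercluster} is a component of $\eta'$. A \emph{pair} is an ordered pair $(a,b)$ of points of $\eta$ in the same supercluster.

For a translation-covariant sum over points, clusters or tuples of these, $\I[\cdot]$ denotes its mean per unit volume. By stationarity it does not matter to which of its points a term is assigned. For instance,
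\begin{align}\label{eq:pairs}
\I\Big[\sum_{\text{pairs}}\phi(\bar b-\bar a)\Big]=t\phi(0)+t^2\int\phi\,\tau_{t'} .
\end{align}

We first remove very long displacements.

\begin{Lem}\label{lem:far}
With $r^2:=4L^7M(s)/s$ we have $\int_{|z|>r}|z|^2\tau_{t'}(z)\,dz\le CL^2M(s)$.
\end{Lem}
\begin{proof}
Put $\Lambda^2:=LM(s)/s$, so that $r=2L^3\Lambda$. For each pair with $a\ne b$ choose a self-avoiding path from $a$ to $b$ in $\eta'$. Its sprinkled points cut it into $k$ stretches, with displacements $d_1,\dots,d_k$. Let $S:=\sum_j|d_j|\ind\{|d_j|>\Lambda\}$, so that $|\bar b-\bar a|\le k\Lambda+S$.

We use Mecke and BK together with $\varepsilon\|u_{Ls}\|_1\le CL$. Marking up to three sprinkled points gives $\I[\sum k^3]\le CL^4s$. Marking one or two stretches gives
\[
\I\Big[\sum S^2\Big]\le CL^2\int|z|^2u_s+CL^2\cdot\frac Ls\Big(\int_{|z|>\Lambda}|z|u_s\Big)^2\le CL^2M(s).
\]
Here each of the two outer parts of the path contributes $CL$. The part between two marked stretches contributes $\varepsilon+\varepsilon^2\|u_{Ls}\|_1\le CL/s$.

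Let $|\bar b-\bar a|>r$. If $k\le L^3$, then $|\bar b-\bar a|\le2S$. Otherwise $|\bar b-\bar a|^2\le2k^3\Lambda^2/L^3+2S^2$. Now apply \eqref{eq:pairs}.
\end{proof}

\begin{Lem}\label{lem:fourier}
There is a constant $C$ with the following property. For every $L\ge2$ and $\kappa>0$, if $s$ is large enough and $g(s)$ is small enough, then for all $\lambda\in\R^d$
\begin{align}
\int(1-\cos\lambda\cdot z)\,\tau_{t'}(z)\,dz\le CL^2M(s)|\lambda|^2+\kappa s .
\end{align}
\end{Lem}
\begin{proof}
Write $\psi(z):=1-\cos\lambda\cdot z$, and let $m(K)$ be the barycentre of the positions in a cluster $K$. We use parameters $\delta$, $\Delta$, $n_0$ and $w$, which will be chosen in this order depending on $L$ and $\kappa$. A cluster is \emph{big} if it has at least $\delta s^2$ points.

\emph{Step 1: passages through a cluster.} Suppose that a self-avoiding path from $a$ to $b$ in $\eta'$ meets a cluster $K$. Let $x:=a$ if $a\in K$, and otherwise let $x$ be the sprinkled point preceding the first visit to $K$. Define $x'$ in the same way from the end $b$. We call $(K,x,x')$ a \emph{passage} of the pair $(a,b)$.

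The parts of the path before $x$ and after $x'$ are disjoint and avoid $K$. Conditioning on $K$ and using Mecke and BK gives, for translation-invariant $\phi\ge0$,
\begin{align}\label{eq:passage}
\I\Big[\sum_{\text{pairs}}\ \sum_{\text{passages}}\phi(K,x,x')\Big]\le\I\Big[\sum_K\iint\phi(K,x,x')\,\mu_K(dx)\mu_K(dx')\Big],
\end{align}
where $\mu_K:=\sum_{y\in K}\delta_y+CL\,\ind_{N(K)}\,dx$ has mass at most $CL|K|$. Since $\I[\sum_K|K|\sum_{y\in K}(1+|\bar y-m(K)|^2)]\le CM(s)$, we obtain
\begin{align}\label{eq:QV}
\I\Big[\sum_{\text{pairs}}\ \sum_{\text{passages}}\big(|\bar x-m(K)|^2+|\bar x'-m(K)|^2\big)\Big]\le CL^2M(s).
\end{align}

Call a pair \emph{irregular} if some self-avoiding path between its points meets a cluster that is not big, or has two consecutive sprinkled points. By \eqref{eq:passage} and \eqref{eq:tail} for the first case, and by BK for the second,
\begin{align}\label{eq:irregular}
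\I[\#\text{irregular pairs}]\le CL^2\big(\sqrt\delta\,s+1\big).
\end{align}

\emph{Step 2: the network of big clusters.} For distinct big clusters $K,K'$ let $U(K,K')\subset X$ be the set of points adjacent to both and to no third big cluster, and put $W(K,K'):=\varepsilon|U(K,K')|$. Define
\[
\cV:=\Big\{K\text{ big}\ \Big|\ |K|\le s^2/\delta,\ \sum_{K'}W(K,K')\le\Delta\Big\},\qquad P:=W\ind\{W\le w\}\ \text{ on }\cV\times\cV,
\]
with $P(K,K):=0$. An edge $\{K,K'\}$ with $P(K,K')>0$ is \emph{open} if $U(K,K')$ contains a sprinkled point. The sets $U(K,K')$ are disjoint, so given $\eta$ the edges are open independently, with probabilities $1-e^{-P(K,K')}$.

We call the following objects \emph{defects} and bound their intensities. By \eqref{eq:tail} and BK, the mean number of $j$-tuples of distinct big clusters adjacent to a given point is at most $(C/\sqrt\delta s)^j$.
\begin{itemize}
\item Big clusters outside $\cV$. We have $\I[\sum|K|^2]\le Cs$ and $\I[\sum W]\le C/(\delta s^3)$, so their intensity is at most $C(\delta^2+1/(\delta\Delta))s^{-3}$.
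\item Sprinkled points adjacent to three big clusters. Their intensity is at most $C\delta^{-3/2}s^{-4}$.
\item Sprinkled points in a set $U(K,K')$ with $W(K,K')>w$. If $a\in K$ and $y,y'\in N(K)$, then some point of $K$ has disjoint paths to $a$, $y$ and $y'$. The same holds for $K'$, so BK gives
\[
\I\Big[\sum_{K\ne K'}|K||K'|\,|N(K)\cap N(K')|^2\Big]\le Cs^2\int(u_s*u_s)^2=Cs^3g(s).
\]
Their intensity is thus at most $\I[\sum W^2]/w\le Cg(s)\delta^{-2}w^{-1}s^{-3}$.
\end{itemize}

\emph{Step 3: walks and open paths.} For a walk $\gamma=(K_0,\dots,K_k)$ in $\cV$ let $P(\gamma):=\prod_iP(K_{i-1},K_i)$. Let $P^*(\gamma)\le P(\gamma)$ be the probability, given $\eta$, that $\gamma$ is self-avoiding and open, and is the only such walk from $K_0$ to $K_k$ with at most $2n_0$ steps. For fixed $K_0$,
\[
\sum_{\gamma:\ k\le2n_0}\big(P(\gamma)-P^*(\gamma)\big)\le C(n_0,\Delta)\,w .
\]
Indeed, summing over a free step costs at most $\Delta$, while a step that must land in a given set of at most $2n_0+1$ clusters costs at most $(2n_0+1)w$. Such a step is present if $\gamma$ intersects itself. It is also present if a second open path exists, for then an open path with at most $2n_0$ edges, none of them in $\gamma$, joins two vertices of $\gamma$. Finally $1-e^{-P}\ge(1-w)P$.

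The clusters in $\cV$ have intensity at most $C\delta^{-2}s^{-3}$ and size at most $s^2/\delta$. Hence, for bounded translation-invariant $\phi\ge0$,
\begin{align}\label{eq:tree}
\I\Big[\sum_{\gamma:\ k\le2n_0}|K_0||K_k|P(\gamma)\phi(\gamma)\Big]\le\I\Big[\sum_{\text{pairs}}\phi(\gamma_{ab})\Big]+C(\delta,n_0,\Delta)\,w\,s\,\|\phi\|_\infty .
\end{align}
Here $\gamma_{ab}$ is the unique open self-avoiding walk with at most $2n_0$ steps from the cluster of $a$ to that of $b$, and pairs without such a unique walk are omitted.

\emph{Step 4: making the operator a contraction.} Consider translation-invariant complex functions of a cluster in $\cV$ and of $\eta$, with inner product $(\phi_1,\phi_2):=\I[\sum_K\overline{\phi_1(K)}\phi_2(K)]$. Let $f(K):=|K|$.

Taking $\phi=1$ in \eqref{eq:tree} gives $\sum_{k\le n_0}(f,P^kf)\le CLs$ for small $w$. So there is $1\le n\le n_0$ with $(f,P^nf)\le CLs/n_0$. Put
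\[
h_0:=\sum_{k<n}P^kf,\qquad\cV':=\{K\in\cV\mid P^nf(K)\le f(K)/2\}.
\]
The clusters in $\cV\setminus\cV'$ have intensity at most $CL\delta^{-2}n_0^{-1}s^{-3}$, and we count them as defects too.

Let $P'$ be the restriction of $P$ to $\cV'$. On $\cV'$ we have $P'h_0\le h_0-f/2$. As $h_0/f$ is bounded, it follows that $P'h_0\le\vartheta h_0$ for some constant $\vartheta<1$, and that
\[
h:=\sum_{k\ge0}(P')^kf\le2h_0 .
\]
The kernel $P'_\lambda(K,K'):=P'(K,K')e^{i\lambda\cdot(m(K')-m(K))}$ defines a self-adjoint operator on functions on $\cV'$. By the Schur test with $h_0$, its norm is at most $\vartheta$.

\emph{Step 5: the Dirichlet principle.} Since $1-P'_\lambda$ is positive and $(1-P')h=f$,
\[
(f,(1-P'_\lambda)^{-1}f)\ge2(f,h)-(h,(1-P'_\lambda)h)=(f,h)-(h,(P'-P'_\lambda)h).
\]
Expanding both resolvents in walks on $\cV'$, this reads
\begin{align}\label{eq:dirichlet}
\I\Big[\sum_\gamma|K_0||K_k|P'(\gamma)\,\psi\big(m(K_k)-m(K_0)\big)\Big]\le\I\Big[\sum_{K,K'}h(K)h(K')P'(K,K')\,\psi\big(m(K')-m(K)\big)\Big].
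\end{align}
Because $h\le2h_0$, the right side is at most four times the left side of \eqref{eq:tree} with
\[
\phi(\gamma):=\sum_i\psi\big(m(K_i)-m(K_{i-1})\big)\le4n_0 .
\]
The walk $\gamma_{ab}$ lifts to a self-avoiding path in $\eta'$. If $y$ is its sprinkled point between $K_{i-1}$ and $K_i$, the $i$th term of $\phi$ is at most $|\lambda|^2(|\bar y-m(K_{i-1})|^2+|\bar y-m(K_i)|^2)$. By \eqref{eq:QV} and \eqref{eq:tree}, both sides of \eqref{eq:dirichlet} are therefore at most
\begin{align}\label{eq:bound}
CL^2M(s)|\lambda|^2+C(\delta,n_0,\Delta)\,w\,s .
\end{align}

\emph{Step 6: conclusion.} The defects have total intensity at most $\beta s^{-3}$, where
\[
\beta:=C\Big(\delta^2+\frac1{\delta\Delta}+\frac L{\delta^2n_0}+\frac1{\delta^{3/2}s}+\frac{g(s)}{\delta^2w}\Big).
\]
By BK, the sum of the cubed sizes of the superclusters has $\I[\cdot]\le C(Ls)^3$. H\"older's inequality then shows that the number of pairs in superclusters containing a defect has $\I[\cdot]\le CL^2\beta^{1/3}s$. We discard these pairs and the irregular ones, using $\psi\le2$.

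For every other pair, the clusters $K_a\ni a$ and $K_b\ni b$ are joined by an open self-avoiding walk in $\cV'$. By a union bound given $\eta$, the sum of $\psi(m(K_b)-m(K_a))$ over these pairs has $\I[\cdot]$ at most the left side of \eqref{eq:dirichlet}. Moreover
\[
\psi(\bar b-\bar a)\le3\big[\psi(\bar a-m(K_a))+\psi(m(K_b)-m(K_a))+\psi(\bar b-m(K_b))\big],
\]
and the two outer terms are controlled by \eqref{eq:QV}. With \eqref{eq:pairs}, \eqref{eq:irregular} and \eqref{eq:bound} we arrive at
\[
\int\psi\,\tau_{t'}\le CL^2M(s)|\lambda|^2+\Big(CL^2\big(\sqrt\delta+1/s+\beta^{1/3}\big)+C(\delta,n_0,\Delta)\,w\Big)s .
\]
Take $\delta$ small, then $\Delta$ and $n_0$ large, then $w$ small. The bracket is then less than $\kappa$ for large $s$ and small $g(s)$.
\end{proof}

\noindent\emph{Proof of Proposition \ref{prop:B}.}
Let $r$ be as in Lemma \ref{lem:far}. By that lemma and \eqref{eq:M},
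\[
M(Ls)\le CL^2M(s)+C\int_{|z|\le r}|z|^2\tau_{t'}(z)\,dz .
\]
The integral is at most $Cr^2Ls\le CL^8M(s)$, which proves the first claim.

For the second, apply Lemma \ref{lem:fourier} with $\kappa=L^{-5}$ and average over a centred Gaussian vector $\lambda$ with covariance $r^{-2}\,\mathrm{Id}$. Since $1-e^{-|z|^2/2r^2}\ge|z|^2/4r^2$ for $|z|\le r$, we get
\[
\int_{|z|\le r}|z|^2\tau_{t'}(z)\,dz\le CL^2M(s)+4\kappa sr^2\le CL^2M(s).
\]
The constants do not depend on $L$. \qed

\end{document}
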